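# Positive first L²-Betti number implies uniqueness of the Cartan subalgebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a countable group with $\beta_1^{(2)}(\Gamma)>0$. We prove that for every free ergodic probability measure preserving action $\Gamma\curvearrowright X$, the II$_1$ factor $L^\infty(X)\rtimes\Gamma$ has a unique Cartan subalgebra up to unitary conjugacy. This is the degree one case of a conjecture of Popa and Vaes. The same holds for every ergodic measure preserving equivalence relation with positive first $L^2$-Betti number, twisted by any 2-cocycle. Consequently, Gaboriau's first $L^2$-Betti number is an isomorphism invariant of II$_1$ factors that have a Cartan subalgebra. We also prove that $L\Gamma$ has no Cartan subalgebra. No approximation property is assumed.

## 1. Introduction

By Feldman and Moore [FM77], a separable II$_1$ factor with a Cartan subalgebra has the form $L_\nu(\mathcal R)$, where $\mathcal R$ is an ergodic countable probability measure preserving (pmp) equivalence relation and $\nu$ is a scalar 2-cocycle. If the Cartan subalgebra is unique, all invariants of $\mathcal R$ become invariants of the factor. A group is *$\mathcal C$-rigid* if, for each of its free ergodic pmp actions, the crossed product has a unique Cartan subalgebra up to unitary conjugacy.

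Popa and Vaes [PV14a] conjectured that every group with a nonzero $\ell^2$-Betti number is $\mathcal C$-rigid; see also [Io18, Problem I]. The best previous results in this direction are the following.

* Building on Ozawa and Popa [OP10], Popa and Vaes proved $\mathcal C$-rigidity for *weakly amenable* groups with $\beta_1^{(2)}>0$ [PV14a]. They also proved it for weakly amenable, nonamenable, bi-exact groups, such as non-elementary hyperbolic groups, and for their products [PV14b].
* Ioana [Io15] proved it for a large class of amalgamated free products. Dabrowski and Ioana [DI16] extended this to certain groups having an unbounded cocycle with finitely supported values. Certain iterated extensions were treated in [CIK15].
* For groups with $\beta_1^{(2)}>0$, uniqueness among *group measure space* Cartan subalgebras was proved under additional rigidity assumptions on the group or the action [CP13, Va13, Io12].

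We prove the conjecture in degree one without additional assumptions, and for arbitrary equivalence relations.

**Theorem A.** *Let $\mathcal R$ be an ergodic countable pmp equivalence relation on a standard probability space $(X,\mu)$ with $\beta_1^{(2)}(\mathcal R)>0$, and let $\nu\in Z^2(\mathcal R,\mathbb T)$. Every Cartan subalgebra of $L_\nu(\mathcal R)$ is unitarily conjugate to $L^\infty(X)$.*

*In particular, every countable group $\Gamma$ with $\beta_1^{(2)}(\Gamma)>0$ is $\mathcal C$-rigid.*

Popa [Po06a] showed that Gaboriau's $L^2$-Betti numbers [Ga02] yield invariants of the factors in his class $\mathcal{HT}$. In degree one, no restriction on the Cartan subalgebra is needed.

**Corollary B.** *Let $M$ be a separable II$_1$ factor with a Cartan subalgebra. The first $L^2$-Betti number of the associated equivalence relation does not depend on the Cartan subalgebra. If it is finite and nonzero, then $M$ has trivial fundamental group. For free ergodic pmp actions of arbitrary countably infinite groups,*
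$$L^\infty(X)\rtimes\Gamma\cong L^\infty(Y)\rtimes\Lambda\quad\Longrightarrow\quad\beta_1^{(2)}(\Gamma)=\beta_1^{(2)}(\Lambda).$$

**Theorem C.** *Let $\Gamma$ be a countable group with $\beta_1^{(2)}(\Gamma)>0$.*

1. *For every trace preserving action on a tracial von Neumann algebra $B$, every regular amenable subalgebra $A\subset B\rtimes\Gamma$ satisfies $A\prec B$. In particular, $L\Gamma$ has no diffuse regular amenable subalgebra.*
2. *For every tracial von Neumann algebra $Q$, including $Q=\mathbb C$, the algebra $Q\mathbin{\bar\otimes}L\Gamma$ has no Cartan subalgebra.*
3. *Every finite direct product of such groups is $\mathcal C$-rigid.*

Apart from these products, we do not address the conjecture in degrees $n\ge2$.

### The method

Let $A\subset M$ be amenable. In [OP10, PV14a, PV14b], finitely supported multipliers $\varphi$ are used to make the functionals $x\otimes a^{\rm op}\mapsto\tau(x\varphi(a))$ normal on a suitable tensor product of $M$ and $A^{\rm op}$. We use instead the semigroup $\varphi_t$ associated with a cocycle into the regular representation. These maps need not even be compact. We show nevertheless that the corresponding functionals have a substantial normal part, unless $\varphi_t\to\mathrm{id}$ uniformly on the normalizer of $A$.

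To do so, we dilate $\varphi_t$ to embeddings $\alpha_t$ such that $\alpha_t(x)-\varphi_t(x)$ is a weak limit of sums of free semicircular increments (Section 3). Each increment has the form $\ell+\ell^*$ for a creation operator $\ell$. Injectivity of $A$ allows us to replace $\ell$ by an operator commuting with the right action of $\alpha_t(A)$. The range of this operator lies in the normal part of the bimodule, so all increments compress to zero on the singular part (Section 4). This is the main new step. Section 5 then follows the strategy of [OP10, PV14a].

Deformations built from free stochastic differential equations are due to Shlyakhtenko [Sh09] and Dabrowski [Da10], and were applied to Cartan subalgebras in [DI16]. There the dilation had to lie inside an amalgamated free product, which is not needed here. Our use of injectivity is inspired by the central state arguments of [BC15, Oz15].

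### Conventions

A tracial von Neumann algebra carries a fixed faithful normal tracial state $\tau$. Inclusions and embeddings of tracial algebras are unital and trace preserving. We write $\mathcal N_M(A)$ for the group of unitaries of $M$ normalizing $A$, and $L^{\infty-}(N)=\bigcap_{p<\infty}L^p(N)$. Amenable means injective. The commutant of an injective algebra in any normal representation is injective.

For $B\subset M$ and a left $B$-module $K$, the space $L^2(M)\otimes_BK$ has inner product $\langle x\otimes\xi,y\otimes\eta\rangle=\langle E_B(y^*x)\xi,\eta\rangle$. The basic construction $\langle M,e_B\rangle$ is the commutant of the right $B$-action on $L^2(M)$. It acts on $L^2(M)\otimes_BK$ by $T\otimes1$.

By [Po06b], the intertwining relation $A\prec_MB$ fails exactly when there is a net $a_j\in\mathcal U(A)$ with $\|E_B(xa_jy)\|_2\to0$ for all $x,y\in M$. Cartan subalgebras $A,B$ of a II$_1$ factor $M$ with $A\prec_MB$ are unitarily conjugate [Po06a, Theorem A.1].

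## 2. The main technical theorem

The following definition lists the properties that we need of the Gaussian constructions in [PS12, Si11, Ho16]. They are verified in Section 6.

**Definition 2.1.** Let $B\subset M$ be tracial, and let $\mathcal G\subset\mathcal N_M(B)$ be a group that contains $\mathcal U(B)$ and generates $M$. A *regular Gaussian deformation* consists of a tracial algebra $N\supset M$, a one-parameter group $(\theta_s)$ of trace preserving automorphisms of $N$ fixing $B$ pointwise, and a self-adjoint $\gamma\in L^{\infty-}(N)$ commuting with $B$, subject to these conditions.

* **(G1)** $E_M(\gamma)=0$ and $E_M(\gamma x\gamma)=E_B(x)$ for $x\in M$.
* **(G2)** For each $u\in\mathcal G$ there are a self-adjoint $h_u\in L^{\infty-}(N)$ commuting with $B$ and an element $\psi_u\in\mathcal Z(B)_+$ such that
$$\theta_s(u)=e^{ish_u}u,\qquad E_M(e^{ish_u})=e^{-s^2\psi_u/2}\qquad(s\in\mathbb R).$$
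* **(G3)** Each $h_u$ is an $L^2$-limit of finite sums $h=\sum_rz_rv_r\gamma v_r^*$ with $z_r=z_r^*\in\mathcal Z(B)$, $v_r\in\mathcal G$ and $E_M(h^2)\le\psi_u$.
* **(G4)** The $M$-$M$-bimodule $L^2(N)\ominus L^2(M)$ embeds into $L^2(M)\otimes_B\mathcal L$ for some $B$-$M$-bimodule $\mathcal L$.

Fix such data until the end of Section 5. Put $\varphi_t=E_M\circ\theta_{\sqrt t}|_M$. These maps are $B$-bimodular, and for $u\in\mathcal G$ we have
$$\varphi_t(u)=e^{-t\psi_u/2}u=E_M(\theta_{-\sqrt t}(u)).$$
So $(\varphi_t)$ is a strongly continuous semigroup of self-adjoint, hence positive, contractions on $L^2(M)$. For $x\in M$ it follows that
$$\begin{aligned}\|\theta_s(x)-x\|_2^2&=2\langle(1-\varphi_{s^2})x,x\rangle\\&\le2\big(\|x\|_2^2-\|\varphi_{s^2}(x)\|_2^2\big)=2\|\theta_s(x)-E_M(\theta_s(x))\|_2^2.\end{aligned}\tag{2.1}$$
Call a subset of $M$ *rigid* if $\|\theta_s(x)-x\|_2\to0$ uniformly on it as $s\to0$. The left side of (2.1) is nondecreasing in $|s|$, so it suffices to check this along one sequence of positive numbers tending to zero.

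**Theorem 2.2.** *Let $A\subset M$ be an amenable von Neumann subalgebra and put $P=\mathcal N_M(A)''$. At least one of the following holds.*

* **(a)** *$A\prec_MB$.*
* **(b)** *There is a nonzero $P$-central positive functional on $\langle M,e_B\rangle$ that is normal on $M$.*
* **(c)** *There is a nonzero projection $p\in P'\cap M$ such that $\mathcal U(P)p$ is rigid.*

## 3. A dilation with free semicircular increments

Let $D\subset F\subset\widetilde M$ be tracial algebras, and let $\sigma$ be a standard semicircular element. Say that $S=S^*\in\widetilde M$ is *semicircular over $(F,D)$ with variance $v$* if $(F,S)$ has the same joint moments as $(F,\sqrt v\,\sigma)$ in $F*_D(D\mathbin{\bar\otimes}W^*(\sigma))$.

We use two standard facts [Sh99]. First, the moments $\tau(y_0\sigma y_1\cdots\sigma y_p)$, $y_j\in F$, are given by a universal formula. It is a sum, over noncrossing pairings, of expressions built from the $y_j$ using multiplication, $E_D$ and $\tau$.

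Second, on the Fock space $\bigoplus_{k\ge1}L^2(F)^{\otimes_Dk}$, the creation operator $\ell\xi=1\otimes\xi$ commutes with $D$ and satisfies
$$\ell^*y\ell=E_D(y)\qquad(y\in F).\tag{3.1}$$
In the state given by $1\in L^2(F)$, the pair $(F,\ell+\ell^*)$ has the same moments as $(F,\sigma)$. Since the trace on $\widetilde M$ is faithful, every $S$ as above yields a $*$-homomorphism
$$\kappa:C^*(F,\ell+\ell^*)\to\widetilde M,\qquad\kappa|_F=\mathrm{id},\qquad\sqrt v\,\kappa(\ell+\ell^*)=S.\tag{3.2}$$

Let $\mathbb D$ be the set of dyadic rationals in $[0,1]$.

**Proposition 3.1.** *There exist a tracial algebra $\widetilde M$, increasing subalgebras $(F_t)_{t\in\mathbb D}$ containing $M$, a subalgebra $B\subset D\subset F_0$ with $E_D|_M=E_B$, embeddings $\alpha_t:M\to F_t$, and elements $S_{s,t}\in F_t$ for $s<t$, with the following properties.*

1. *$E_M\circ\alpha_t=\varphi_t$. In particular, $\|\alpha_t(x)-x\|_2\to0$ as $t\to0$ for each $x\in M$.*
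2. *$S_{s,t}$ is semicircular over $(F_s,D)$ with variance $t-s$.*
3. *For $x\in M$ and $t\in\mathbb D$, the element $\alpha_t(x)-\varphi_t(x)$ belongs to the $\sigma$-weakly closed linear span $\mathcal X$ of*
$$\{aS_{s,s'}b\ :\ s<s'\text{ in }\mathbb D,\ \ a,b\in\mathcal N_{F_s}(D)\}.$$

**Proof.**

*Step 1: a discrete Markov chain.* We use iterated amalgamated free products, as in [AD06]. Fix $\varepsilon=2^{-n}$; the dependence on $n$ is suppressed. Put $M_0=M$ and $\beta_0=\mathrm{id}$. Given an embedding $\beta_{k-1}:M\to M_{k-1}$ that fixes $B$ pointwise, let
$$M_k=M_{k-1}*_MN,$$
where $M\subset N$ is identified with $\beta_{k-1}(M)$. Let $\iota_k:N\to M_k$ be the canonical embedding, so that $\iota_k|_M=\beta_{k-1}$. Put
$$\beta_k=\iota_k\circ\theta_{\sqrt\varepsilon}|_M,\qquad\gamma_k=\iota_k(\gamma),$$
and write $E_k$ for the expectation onto $M_k$.

We have $E_{k-1}\iota_k=\beta_{k-1}E_M$. For $j\le k$ and $v\in\mathcal G$ this gives
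$$E_j\beta_k=\beta_j\varphi_{(k-j)\varepsilon},\qquad\|\beta_k(v)-\beta_j(v)\|_2^2\le(k-j)\varepsilon\|\psi_v\|.\tag{3.3}$$
Moreover,
$$E_{k-1}(\gamma_k)=0,\qquad E_{k-1}(\gamma_ky\gamma_k)=E_B(y)\qquad(y\in M_{k-1}).\tag{3.4}$$
Indeed, for $y\in\beta_{k-1}(M)$ the second formula is (G1). For $y\perp\beta_{k-1}(M)$ both sides vanish, the left one by freeness. Here and below, freeness identities extend to $L^{\infty-}$ by Hölder's inequality and approximation.

*Step 2: a central limit estimate.* Let $j<l\le1/\varepsilon$ and $S=\sqrt\varepsilon\sum_{j<k\le l}\gamma_k$. Work in
$$M_l*_B\big(B\mathbin{\bar\otimes}W^*(\sigma_1,\dots,\sigma_l)\big),$$
where the $\sigma_k$ are free standard semicirculars, and put $S'=\sqrt\varepsilon\sum_{j<k\le l}\sigma_k$. We claim that for contractions $y_0,\dots,y_p\in M_j$,
$$|\tau(y_0Sy_1\cdots Sy_p)-\tau(y_0S'y_1\cdots S'y_p)|\le C_p\sqrt\varepsilon,\tag{3.5}$$
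where $C_p$ depends only on $p$ and $\gamma$.

We use Lindeberg's replacement method. For $j<k\le l$ put
$$Y_k=\sqrt\varepsilon\Big(\sum_{j<r<k}\gamma_r+\sum_{k<r\le l}\sigma_r\Big),\qquad Q_k=M_{k-1}\vee\{\sigma_r:r>k\}.$$
The noncommutative Burkholder–Gundy inequality [PX97] implies $\|\sum d_r\|_q\le c_q(\sum\|d_r\|_q^2)^{1/2}$ for martingale differences $d_r$ and $2\le q<\infty$. Hence $\|Y_k\|_q$ is bounded independently of $\varepsilon,j,k,l$.

The algebras $Q_k$ and $B\mathbin{\bar\otimes}W^*(\sigma_k)$ are free over $B$. The algebras $Q_k$ and $M_k$ are free over $M_{k-1}$. Together with (3.4), this shows that for both $\zeta=\sigma_k$ and $\zeta=\gamma_k$,
$$\tau(y\zeta)=0,\qquad\tau(y\zeta y'\zeta)=\tau(E_B(y)E_B(y'))\qquad(y,y'\in L^{\infty-}(Q_k)).$$
Substitute $Y_k+\sqrt\varepsilon\,\zeta$ for $S$ in the moment in (3.5), and expand in $\zeta$. The terms of degree at most two agree for the two choices of $\zeta$. The other terms are $O(\varepsilon^{3/2})$ by Hölder's inequality. Telescoping over at most $1/\varepsilon$ values of $k$ proves (3.5).

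*Step 3: the limit.* Fix a free ultrafilter $\mathfrak u$ on the index $n$. For $t\in\mathbb D$, the number $t/\varepsilon$ is an integer for large $n$. Using tracial ultraproducts, put
$$F_t=\prod_{\mathfrak u}M_{t/\varepsilon},\qquad\widetilde M=F_1,\qquad D=B^{\mathfrak u},\qquad\alpha_t(x)=(\beta_{t/\varepsilon}(x))_n.$$
Then $E_D\circ\alpha_t=E_B$, the unitaries $\alpha_t(v)$ for $v\in\mathcal G$ normalize $D$, and (1) follows from (3.3).

For $s<t$, let $S^{(n)}$ be the sum $S$ of Step 2 with $j=s/\varepsilon$ and $l=t/\varepsilon$. Its moments converge to those of a semicircular law supported in $[-2,2]$. For even $q>p$ we therefore have
$$\limsup_n\big\|S^{(n)}1_{\{|S^{(n)}|>3\}}\big\|_p^p\le3^{p-q}2^q.$$
Letting $q\to\infty$, we see that truncation at $3$ changes $S^{(n)}$ by $o(1)$ in every $L^p$. Let $S_{s,t}\in F_t$ be given by the sequence of truncations. It commutes with $D$. Since (3.5) is uniform in the coefficients and $E_D$ is computed coordinatewise, the universal moment formula gives (2).

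*Step 4: an approximate stochastic equation.* To prove (3), it suffices by linearity and normality to treat $x=u\in\mathcal G$. Write $\psi=\psi_u$, and fix a finite sum $h=\sum_rz_rv_r\gamma v_r^*$ as in (G3). Let $\Delta$ be a negative power of $2$ such that $t/\Delta$ is an integer. For multiples $s$ of $\Delta$, define
$$m(s)=e^{s\psi/2}\alpha_s(u),\qquad H_s=\sum_rz_r\alpha_s(v_r)S_{s,s+\Delta}\alpha_s(v_r)^*.$$
We claim that, for $0\le s<t$,
$$m(s+\Delta)=(1+iH_s)m(s)+R_s,\qquad E_{F_s}(R_s)=0,\qquad\|R_s\|_2\le\sqrt\Delta\,\delta.\tag{3.6}$$
Here $\delta=e^{\|\psi\|/2}\|h_u-h\|_2+C\Delta^{1/4}$, and $C$ may depend on $u$ and $h$ but not on $\Delta$ or $s$.

In the discrete model put $m_k=e^{k\varepsilon\psi/2}\beta_k(u)$. Then $\|m_k\|\le e^{\|\psi\|/2}$, and (G2) gives
$$m_k-m_{k-1}=\iota_k(g_\varepsilon)m_{k-1},\qquad g_\varepsilon=e^{\varepsilon\psi/2}e^{i\sqrt\varepsilon h_u}-1.$$
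We have $E_M(g_\varepsilon)=0$ and $\|g_\varepsilon-i\sqrt\varepsilon h_u\|_2=O(\varepsilon)$. For $j=s/\varepsilon$ and $j<k\le j+\Delta/\varepsilon$, put
$$h_{j,k}=\sum_rz_r\beta_j(v_r)\gamma_k\beta_j(v_r)^*,\qquad d_k=m_k-m_{k-1}-i\sqrt\varepsilon\,h_{j,k}m_j.$$
Note that $\iota_k(h)$ is given by the same sum as $h_{j,k}$, with $\beta_{k-1}$ in place of $\beta_j$. By (3.3) and the inequality $\|y\|_4^2\le\|y\|\|y\|_2$, the differences $\beta_{k-1}(v_r)-\beta_j(v_r)$ and $m_{k-1}-m_j$ are $O(\Delta^{1/4})$ in $L^4$. Since $\gamma\in L^4(N)$, Hölder's inequality gives
$$\|\iota_k(h)m_{k-1}-h_{j,k}m_j\|_2\le C\Delta^{1/4}.$$
Thus $\|d_k\|_2\le\sqrt\varepsilon\,(\delta+O(\sqrt\varepsilon))$. Also $d_k\in L^2(M_k)$ and $E_{k-1}(d_k)=0$, so the $d_k$ are orthogonal. Summing over $k$ and passing to the ultraproduct proves (3.6).

*Step 5: a bounded Euler scheme.* In the Fock space of $(F_s,D)$, put $T=\sum_rz_r\alpha_s(v_r)\ell\alpha_s(v_r)^*$. By (3.1) and (G1),
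$$T^*T=\alpha_s(E_M(h^2))\le\|\psi\|.$$
Since $H_s=\sqrt\Delta\,\kappa(T+T^*)$, the element $H_s$ is self-adjoint and $\|H_s\|^2\le4\|\psi\|\Delta$.

Define $y_0=u$ and $y_{s+\Delta}=(1+iH_s)y_s$. As $\|1+iH_s\|^2=1+\|H_s\|^2$, we obtain
$$\|y_t\|\le e^{2\|\psi\|},$$
a bound independent of $h$ and $\Delta$.

Each $y_su^*$ lies in $D'\cap F_s$. Hence $y_s$ is a linear combination of elements of $\mathcal N_{F_s}(D)$, and the same holds for $z_r\alpha_s(v_r)$. It follows that
$$y_t-u=\sum_{s<t}iH_sy_s\in\mathcal X.$$
The errors $e_s=m(s)-y_s\in F_s$ satisfy $e_0=0$ and $e_{s+\Delta}=e_s+(iH_se_s+R_s)$. The term in parentheses is orthogonal to $F_s$, so
$$\|e_{s+\Delta}\|_2^2\le(1+8\|\psi\|\Delta)\|e_s\|_2^2+2\Delta\delta^2.$$
Therefore $\|e_t\|_2^2\le2e^{8\|\psi\|}\delta^2$. Choosing first $h$ and then $\Delta$ makes $\delta$ arbitrarily small. So $m(t)-u$ is an $L^2$-limit of a bounded sequence in $\mathcal X$, and hence belongs to $\mathcal X$.

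Finally, $B\mathcal X\subset\mathcal X$. Multiplying by $e^{-t\psi/2}$ gives $\alpha_t(u)-\varphi_t(u)\in\mathcal X$. ∎

## 4. The increments vanish on the singular part

Fix an amenable subalgebra $A\subset M$ and put $P=\mathcal N_M(A)''$. For $t\in\mathbb D$, let $K_t$ be $L^2(\widetilde M)$ with the $M$-$M$-bimodule structure
$$x\cdot\xi\cdot y=x\xi\alpha_t(y).$$
Let $K_t^{\rm ac}$ be the closed linear span of the ranges of all bounded $M$-$A$-bimodular maps
$$L^2(M)\otimes_BK_t\longrightarrow K_t.$$
By polar decomposition, $K_t^{\rm ac}$ is the largest $M$-$A$-subbimodule of $K_t$ that embeds into a multiple of $L^2(M)\otimes_BK_t$. Let $q_t$ be the projection onto its orthogonal complement, which we call the singular part.

Conjugating an $M$-$A$-bimodular map by the right action of $u\in\mathcal N_M(A)$ gives another such map. Hence $q_t$ commutes with the right action of $P$, as well as with the left action of $M$.

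**Proposition 4.1.** *With $\widetilde M$ acting on $L^2(\widetilde M)$ by left multiplication,*
$$q_t\,\alpha_t(x)\,q_t=\varphi_t(x)\,q_t\qquad(x\in M).$$

**Proof.** By Proposition 3.1(3), it suffices to show that $q_taS_{s,s'}bq_t=0$ for $a,b\in\mathcal N_{F_s}(D)$.

Let $\mathcal I\subset\mathrm B(L^2(\widetilde M))$ be the commutant of the right action of $\alpha_t(A)$. It contains $\widetilde M$, and it is injective because $A$ is amenable. So the homomorphism (3.2) associated with $S_{s,s'}$ extends to a unital completely positive map
$$\Psi:C^*(F_s,\ell)\to\mathcal I.$$
This map is $F_s$-bimodular. Put $L=\Psi(\ell)$. Then $S_{s,s'}=\sqrt{s'-s}\,(L+L^*)$.

By the matrix Schwarz inequality for $\Psi$ and (3.1), for $y_j\in F_s$ and $\xi_j\in K_t$ we have
$$\Big\|\sum_jy_jL\xi_j\Big\|^2\le\sum_{j,k}\langle\Psi(\ell^*y_k^*y_j\ell)\xi_j,\xi_k\rangle=\sum_{j,k}\langle E_D(y_k^*y_j)\xi_j,\xi_k\rangle.$$
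Since $a$ normalizes $D$, we have $E_D(a^*xa)=a^*E_B(x)a$ for $x\in M$. Consequently
$$x\otimes\xi\longmapsto x\,aLa^*\xi$$
defines a contraction $L^2(M)\otimes_BK_t\to K_t$. It is $M$-$A$-bimodular because $aLa^*\in\mathcal I$. Its range therefore lies in $K_t^{\rm ac}$, which means that $q_taL=0$.

Applying this to $b^*$ and taking adjoints gives $L^*bq_t=0$. Hence $q_ta(L+L^*)bq_t=0$. ∎

**Corollary 4.2.** *If $\mathcal U(P)$ is not rigid, there are a sequence $t_n\to0$ in $\mathbb D$, a constant $C$, and unit vectors $\eta_n\in K_{t_n}^{\rm ac}$ such that*
$$\langle x\eta_n,\eta_n\rangle\le C\tau(x)\quad(x\in M_+),\qquad\|y\eta_n-\eta_n\alpha_{t_n}(y)\|\to0\quad(y\in P).\tag{4.1}$$

**Proof.** Put $\zeta_t=q_t1$ and $\delta_t=\|1-\zeta_t\|$. For $u\in\mathcal U(P)$, both $\zeta_t$ and $\zeta_t\alpha_t(u)$ lie in the range of $q_t$. Proposition 4.1 gives
$$\langle\alpha_t(u)\zeta_t,\zeta_t\alpha_t(u)\rangle=\langle\varphi_t(u)\zeta_t,\zeta_t\alpha_t(u)\rangle.$$
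The left side is within $2\delta_t$ of $1$. The right side has modulus at most $\|q_t(\varphi_t(u))\|\le\|\varphi_t(u)\|_2$. Thus $\|\varphi_t(u)\|_2\ge1-2\delta_t$ for all $u\in\mathcal U(P)$.

Since $\mathcal U(P)$ is not rigid, (2.1) shows that $\delta_t$ is bounded away from zero for small $t>0$. Take such numbers $t_n\to0$ and put $\eta_n=\delta_{t_n}^{-1}(1-q_{t_n})1$. Then (4.1) follows from the $M$-$P$-bimodularity of $q_t$ and Proposition 3.1(1). ∎

## 5. Proof of Theorem 2.2

If $\mathcal U(P)$ is rigid, then (c) holds. So we may take vectors $\eta_n$ as in Corollary 4.2. Steps 1 and 2 turn them into a form of the relative weak compactness of [PV14a, Theorem 5.1].

**Step 1: an auxiliary von Neumann algebra.** Let $K=\bigoplus_nK_{t_n}$ and $H=L^2(M)\otimes_BK$. Denote the right action of $M$ on $H$ by $\rho$, and put
$$\mathcal M=(M\cup\rho(A))'',\qquad\mathcal B=(B\cup\rho(A))''.$$
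The projection $e$ onto $1\otimes K$ commutes with $\mathcal B$, and $ex\rho(a)e=E_B(x)\rho(a)e$ for $x\in M$, $a\in A$.

For $v\in\mathcal G$, the unitary $x\otimes\xi\mapsto xv\otimes v^*\xi$ commutes with $\mathcal M$ and maps $1\otimes K$ onto $v\otimes K$. These subspaces span a dense subspace of $H$. Hence $Te=0$ implies $T=0$ for $T\in\mathcal M$. The formula $E(T)e=eTe$ therefore defines a faithful normal conditional expectation
$$E:\mathcal M\to\mathcal B,\qquad E(x\rho(a))=E_B(x)\rho(a).$$

From now on, represent $\mathcal M$ in standard form on $L^2(\mathcal M)$, with conjugation $J$. Let $f$ be the Jones projection of $E$. Its range is spanned by the positive cone vectors of the functionals $\chi\circ E$, $\chi\in\mathcal B_*^+$. In particular, $f$ commutes with the canonical implementation of every automorphism that commutes with $E$. Also $f$ commutes with $\mathcal B$, we have $fTf=E(T)f$ for $T\in\mathcal M$, and $\mathcal MfL^2(\mathcal M)$ is total.

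It follows that $x\otimes\xi\mapsto x\xi$ is a unitary from $L^2(M)\otimes_BfL^2(\mathcal M)$ onto $L^2(\mathcal M)$. We obtain a normal unital representation
$$\pi:\langle M,e_B\rangle\to\mathrm B(L^2(\mathcal M)),\qquad\pi|_M=\mathrm{id},\qquad\pi(e_B)=f.$$
Its range commutes with $\rho(A)$. If $J_M$ is the conjugation of $L^2(M)$, then
$$\operatorname{Ad}(JvJ)\circ\pi=\pi\circ\operatorname{Ad}(J_MvJ_M)\qquad(v\in\mathcal G).\tag{5.1}$$
Indeed, both sides fix $M$. Both send $e_B$ to $v^*fv$, because $\operatorname{Ad}v$ commutes with $E$ and with $E_B$.

For $u\in\mathcal N_M(A)$, conjugation by $\rho(u^*)$ on $H$ gives an automorphism $x\rho(a)\mapsto x\rho(uau^*)$ of $\mathcal M$ that commutes with $E$. Its canonical implementation $U_u$ commutes with $M$, $JMJ$ and $f$, and hence with the range of $\pi$.

**Step 2: an invariant state.** The $M$-$A$-bimodule $K_{t_n}^{\rm ac}$ embeds into a multiple of $H$. Therefore
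$$\Omega_n(x\rho(a))=\langle x\eta_n\alpha_{t_n}(a),\eta_n\rangle$$
defines a *normal* state on $\mathcal M$. Let $\xi_n$ be its vector in the positive cone. Let $\Omega$ be a weak$^*$ cluster point of the vector states of the $\xi_n$ on $\mathrm B(L^2(\mathcal M))$. It has the following properties.

* **(Ω1)** $\Omega(x)=\Omega(JxJ)\le C\tau(x)$ for $x\in M_+$.
* **(Ω2)** $\Omega\circ\pi$ is $A$-central.
* **(Ω3)** $\Omega$ is invariant under $\operatorname{Ad}(uJuJU_u)$ for $u\in\mathcal N_M(A)$.

Property (Ω1) follows from (4.1) and $J\xi_n=\xi_n$.

For $a\in\mathcal U(A)$, (4.1) gives $\Omega_n(a\rho(a^*))\to1$. So $\Omega$ is invariant under $\operatorname{Ad}(a\rho(a^*))$. Since $\rho(A)$ commutes with the range of $\pi$, this proves (Ω2).

Finally, $\Omega_n\circ\operatorname{Ad}(uJuJU_u)$ is the state of $\mathcal M$ given by the vector $u^*\eta_n\alpha_{t_n}(u)$. By (4.1), its norm distance from $\Omega_n$ tends to zero. The Powers–Størmer inequality gives $\|uJuJU_u\xi_n-\xi_n\|\to0$, proving (Ω3).

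By (Ω1) and (Ω3), we have $\Omega|_M=\tau(d\,\cdot)$ for some $d\in(P'\cap M)_+$ with $\tau(d)=1$.

**Step 3: a $P$-central functional.** This step is in the spirit of [PV14a, BIP21]. Let $V_s:L^2(M)\to L^2(N)$ be the isometry $x\mapsto\theta_s(x)$. Let $e_M$ be the projection of $L^2(N)$ onto $L^2(M)$, and put $W_s=e_M^\perp V_s$. By (G4), we may regard $W_s$ as a right $B$-linear contraction into $L^2(M)\otimes_B\mathcal L$. Define completely positive contractions
$$\Theta_s:\langle M,e_B\rangle\to\langle M,e_B\rangle,\qquad\Theta_s(T)=W_s^*(T\otimes1)W_s.$$
Write $\lim_s$ for the limit along a fixed free ultrafilter on the sequence $s=1/k$, and put
$$\Phi(T)=\lim_s\Omega(\pi(\Theta_s(T))).$$
For $x\in M_+$ we have $\Theta_s(x)\le V_s^*xV_s=\varphi_{s^2}(x)$. Hence $\Phi|_M\le C\tau$.

We show that $\Phi$ is $P$-central. For $v\in\mathcal G$, put $w=v-\theta_{-s}(v)=(1-e^{-ish_v})v$. By (G2), both $E_M(ww^*)$ and $E_M(w^*w)$ have norm at most $s^2\|\psi_v\|$. So for $x\in M$,
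$$\|\theta_s(vx)-v\theta_s(x)\|_2=\|wx\|_2\le|s|\,\|\psi_v\|^{1/2}\|x\|_2,$$
and the same bound holds for $\|\theta_s(xv)-\theta_s(x)v\|_2$. Thus $W_s$ intertwines the left and right actions of $v$ up to an error that tends to zero in operator norm.

Fix $T\in\langle M,e_B\rangle$ and put $T_s=\pi(\Theta_s(T))$. The preceding estimate and (5.1) give, for $x,y\in\operatorname{span}\mathcal G$,
$$\Phi(xT)=\lim_s\Omega(xT_s),\qquad\Phi(Tx)=\lim_s\Omega(T_sx),$$
$$\lim_s\Omega(Jy^*J\,T_sx\,JyJ)=\lim_s\Omega(T_sx\,Jy^*yJ).$$
All six expressions are $\|\cdot\|_2$-continuous in $x$ and $y$ on bounded sets. This follows from Cauchy–Schwarz, (Ω1), the bound $\Phi|_M\le C\tau$, and the commutation of $M$ with $JMJ$. By Kaplansky's theorem, the identities hold for all $x,y\in M$.

For $u\in\mathcal N_M(A)$, property (Ω3) now gives
$$\Phi(uT)=\lim_s\Omega(uT_s)=\lim_s\Omega(Ju^*J\,T_su\,JuJ)=\lim_s\Omega(T_su)=\Phi(Tu).$$
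By linearity and $\|\cdot\|_2$-continuity, $\Phi$ is $P$-central. If $\Phi(1)>0$, then (b) holds.

**Step 4: if $\Phi(1)=0$, a corner of $A$ is rigid.** For a bounded right $B$-linear operator $Y:L^2(M)\to L^2(N)$, define the seminorm
$$\|Y\|_\Omega=\Omega(\pi(Y^*Y))^{1/2}.$$
Since $\Phi(1)=0$, the numbers $\epsilon_s=\|e_M^\perp V_s\|_\Omega$ tend to zero along some sequence $s\to0$.

Let $a\in\mathcal U(A)$. By (Ω2), $\|Ya\|_\Omega=\|Y\|_\Omega$. Since $V_sa=\theta_s(a)V_s$, we get
$$\|e_M^\perp\theta_s(a)e_MV_s\|_\Omega\le\|e_M^\perp V_sa\|_\Omega+\|e_M^\perp V_s\|_\Omega=2\epsilon_s.$$
Put $y=(1-\varphi_{s^2}(a)^*\varphi_{s^2}(a))^{1/2}\in M$. The left side equals $\|ye_MV_s\|_\Omega$, so $\|yV_s\|_\Omega\le3\epsilon_s$. On the other hand,
$$\|yV_s\|_\Omega^2=\Omega(\varphi_{s^2}(y^2))=\tau(y^2\varphi_{s^2}(d)).$$
Choose $\lambda>0$ and a nonzero spectral projection $p\in P'\cap M$ of $d$ with $\lambda p\le d$. Then
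$$\lambda\|e_M^\perp(\theta_s(a)p)\|_2^2=\lambda\tau(y^2p)\le\tau(y^2d)\le9\epsilon_s^2+\|\varphi_{s^2}(d)-d\|_2.$$
This bound does not depend on $a$. Since $\|\theta_s(p)-p\|_2\to0$, inequality (2.1) shows that $\mathcal U(A)p$ is rigid.

**Step 5: passing to the normalizer.** We use Peterson's mixing argument [Pe09]. Suppose that (a) fails, and choose a net $a_j\in\mathcal U(A)$ with $\|E_B(xa_jy)\|_2\to0$ for all $x,y\in M$.

For any contractions $c_j\in M$ and any $\xi\in L^2(N)\ominus L^2(M)$, the vectors $a_j\xi c_j$ tend weakly to zero. By (G4), it suffices to check this on elementary tensors, where
$$|\langle a_j(x\otimes\zeta)c_j,y\otimes\zeta'\rangle|\le\|E_B(y^*a_jx)\zeta\|\,\|\zeta'\|\to0.$$

Put $r_s=\sup_{a\in\mathcal U(A)}\|\theta_s(ap)-ap\|_2$, so that $r_s\to0$. Let $u\in\mathcal N_M(A)$ and $b_j=u^*a_j^*u\in\mathcal U(A)$. Then $up=(a_jp)(up)(b_jp)$. So the vector $\xi=e_M^\perp\theta_s(up)$ satisfies
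$$\|\xi-a_jp\,\xi\,b_jp\|_2\le2r_s.$$
Taking the weak limit gives $\|\xi\|_2\le2r_s$. By (2.1), $\|\theta_s(up)-up\|_2\le3r_s$ for all $u\in\mathcal N_M(A)$.

Let $w\in N$ be the element of least $2$-norm in the closed convex hull of $\{\theta_s(up)u^*:u\in\mathcal N_M(A)\}$. Then $\|w-p\|_2\le3r_s$. By uniqueness, $\theta_s(u)w=wu$ for all $u\in\mathcal N_M(A)$, and hence $\theta_s(x)w=wx$ for all $x\in P$. For $x\in\mathcal U(P)$ we conclude that
$$\|\theta_s(xp)-xp\|_2\le\|\theta_s(p)-w\|_2+\|w-p\|_2\le7r_s.$$
So (c) holds. This completes the proof of Theorem 2.2. ∎

## 6. Proofs of the main results

For a countable set $I$, give $\mathbb R^I$ the product of standard Gaussian measures. For $\xi\in\ell^2_{\mathbb R}(I)$, the random variable $\widehat\xi(\omega)=\sum_{z\in I}\xi(z)\omega_z$ is centered Gaussian with variance $\|\xi\|^2$. The Wiener chaos decomposition gives an embedding
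$$L^2(\mathbb R^I)\ominus\mathbb C\subset\bigoplus_{n\ge1}\ell^2(I)^{\otimes n}\tag{6.1}$$
that is equivariant under permutations of $I$.

### 6.1. Crossed products

Let $M=B\rtimes\Gamma$, and let $c:\Gamma\to\ell^2_{\mathbb R}(\Gamma)$ be a cocycle for the left regular representation. Using the diagonal action, put
$$N=(B\mathbin{\bar\otimes}L^\infty(\mathbb R^\Gamma))\rtimes\Gamma,\qquad\mathcal G=\{bu_g:b\in\mathcal U(B),\,g\in\Gamma\},\qquad\gamma=\widehat{\delta_e}.$$
Let $\theta_s$ fix $B\mathbin{\bar\otimes}L^\infty(\mathbb R^\Gamma)$ pointwise and send $u_g$ to $e^{is\widehat{c(g)}}u_g$.

Since $u_g\gamma u_g^*=\widehat{\delta_g}$, (G1) follows from independence. Property (G2) holds with $h_{bu_g}=\widehat{c(g)}$ and $\psi_{bu_g}=\|c(g)\|^2$. Restricting $c(g)$ to finite subsets of $\Gamma$ gives (G3).

By (6.1), $L^2(N)\ominus L^2(M)$ embeds into the sum of the bimodules $\ell^2(\Gamma)^{\otimes n}\otimes L^2(M)$, $n\ge1$, with diagonal left $\Gamma$-action. Write $\delta_{bu_g}=\delta_g$. Comparing inner products shows that the map
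$$v_0\otimes\cdots\otimes v_n\longmapsto(\delta_{v_0}\otimes\delta_{v_0v_1}\otimes\cdots\otimes\delta_{v_0\cdots v_{n-1}})\otimes v_0\cdots v_n\qquad(v_j\in\mathcal G)\tag{6.2}$$
identifies $L^2(M)^{\otimes_B(n+1)}$ with the $n$-th of these bimodules. This proves (G4).

**Proof of Theorem C.** Since $\beta_1^{(2)}(\Gamma)>0$, the group $\Gamma$ is nonamenable and has an unbounded cocycle $c:\Gamma\to\ell^2_{\mathbb R}(\Gamma)$ [PT11].

(1) Apply Theorem 2.2, with $P=M$. In case (b), restriction to $\ell^\infty(\Gamma)\subset\langle M,e_B\rangle$ gives, after normalization, an invariant mean on $\Gamma$. In case (c), $\|(\theta_s(u_g)-u_g)p\|_2\to0$ uniformly in $g$. Applying $E_M$ shows that $(1-e^{-s^2\|c(g)\|^2/2})\|p\|_2\to0$ uniformly in $g$, so $c$ is bounded. Both cases are impossible, and hence $A\prec B$. For $B=\mathbb C$, this says that $A$ is not diffuse.

(2) If $A\subset Q\mathbin{\bar\otimes}L\Gamma$ is a Cartan subalgebra, then $A\prec Q$ by (1). Passing to relative commutants [Va08, Lemma 3.5] gives $L\Gamma\prec A$. So $L\Gamma$ has a nonzero type I summand, contradicting the nonamenability of $\Gamma$.

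(3) Let $A$ be a Cartan subalgebra of $L^\infty(X)\rtimes(\Gamma_1\times\cdots\times\Gamma_n)$. By (1), $A\prec L^\infty(X)\rtimes\prod_{k\ne j}\Gamma_k$ for every $j$. For a regular subalgebra of a factor, these relations imply $A\prec L^\infty(X)$; see [Va13, Section 2] and the proof of [PV14b, Theorem 1.1]. So $A$ is unitarily conjugate to $L^\infty(X)$. ∎

### 6.2. Equivalence relations

Let $\mathcal R$ be an ergodic countable pmp equivalence relation on $(X,\mu)$, and let $[x]$ be the class of $x$. All identities below hold almost everywhere. A *regular cocycle* is a measurable family $c(x,y)\in\ell^2([x])$, $(x,y)\in\mathcal R$, such that
$$c(x,y)+c(y,z)=c(x,z).$$
It is a *coboundary* if $c(x,y)=\xi(x)-\xi(y)$ for a measurable family $\xi(x)\in\ell^2([x])$. No integrability over $X$ is required.

**Lemma 6.1.** *If $\beta_1^{(2)}(\mathcal R)>0$, there is a real-valued regular cocycle that is not a coboundary.*

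**Proof.** We use the cohomological description $\beta_1^{(2)}(\mathcal R)=\dim_{L\mathcal R}H^1$ from [KPV15, Section 3]. Here $H^1$ is the module of locally square integrable regular cocycles, modulo the coboundaries of elements $\xi\in L^2(\mathcal R)$. The algebra $L\mathcal R$ acts on the right, on each $\ell^2([x])$.

Suppose that every real regular cocycle is a coboundary. Then every regular cocycle $c$ is the coboundary of some measurable $\xi$. Partition $X$ into sets $X_k$ on each of which $\|\xi(x)\|$ is bounded. Then $1_{X_k}\xi\in L^2(\mathcal R)=L^2(L\mathcal R)$. Its right support $r_k$ is equivalent to its left support, so $\tau(r_k)\le\mu(X_k)$.

The projections $p_m=1-\bigvee_{k>m}r_k$ increase to $1$, and $\xi p_m\in L^2(\mathcal R)$. So every element of $H^1$ is annihilated by projections of trace arbitrarily close to $1$. Such a module has dimension zero [Sa05], a contradiction. ∎

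Fix a real regular cocycle $c$, and put $M=L_\nu(\mathcal R)$ and $B=L^\infty(X)$. Let
$$\widetilde X=\{(x,\omega):x\in X,\ \omega\in\mathbb R^{[x]}\},$$
with the probability measure obtained by integrating the Gaussian measures against $\mu$. Declaring $(x,\omega)\sim(y,\omega)$ for $y\in[x]$ defines a pmp equivalence relation $\widetilde{\mathcal R}$, the Bernoulli extension of $\mathcal R$. Pull $\nu$ back to $\widetilde{\mathcal R}$ and put $N=L_\nu(\widetilde{\mathcal R})\supset M$. The circle-valued cocycles
$$((x,\omega),(y,\omega))\longmapsto\exp\big(is\,\widehat{c(x,y)}(\omega)\big)$$
define a one-parameter group $(\theta_s)$ of trace preserving automorphisms of $N$ that fix $L^\infty(\widetilde X)$ pointwise.

For $u\in\mathcal N_M(B)$, define $\bar u\in[\mathcal R]$ by $ubu^*=b\circ\bar u^{-1}$ for $b\in B$. Put
$$\gamma(x,\omega)=\omega_x,\qquad h_u(x,\omega)=\widehat{c(x,\bar u^{-1}x)}(\omega),\qquad\psi_u(x)=\|c(x,\bar u^{-1}x)\|^2.$$
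Let $\mathcal G$ consist of those $u\in\mathcal N_M(B)$ for which $\psi_u$ is bounded. It is a group containing $\mathcal U(B)$.

The relation $\mathcal R$ is covered by the graphs of countably many involutions $T$. Restrict each $T$ to the $T$-invariant sets $\{x:\|c(x,Tx)\|\le m\}$ and extend by the identity. This gives a sequence $v_r\in\mathcal G$ such that the graphs of the $\bar v_r$ cover $\mathcal R$. In particular, $\mathcal G$ generates $M$.

We check Definition 2.1.

* We have $(u\gamma u^*)(x,\omega)=\omega_{\bar u^{-1}x}$. So $E_M(\gamma u\gamma)=1_{\{\bar ux=x\}}u=E_B(u)$, which gives (G1).
* Property (G2) holds by construction.
* Choose measurable sets $X_r$ such that the points $\bar v_r^{-1}x$ with $x\in X_r$ enumerate $[x]$ without repetition. Let $z_r(x)$ be the coordinate of $c(x,\bar u^{-1}x)$ at $\bar v_r^{-1}x$ if $x\in X_r$, and zero otherwise. Then $h_u=\sum_rz_rv_r\gamma v_r^*$ in $L^2$. Each partial sum $h$ satisfies $E_M(h^2)\le\sum_rz_r^2=\psi_u$. This gives (G3).
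* Let $\mathcal H_n$ be the space of square integrable sections of $x\mapsto\ell^2([x])^{\otimes n}$. Applying (6.1) in each fibre embeds $L^2(N)\ominus L^2(M)$ into $\bigoplus_{n\ge1}\mathcal H_n\otimes_BL^2(M)$, with left action $u(\xi\otimes y)=(\xi\circ\bar u^{-1})\otimes uy$. Formula (6.2), with $\delta_v(x)=\delta_{\bar v^{-1}x}$, identifies the $n$-th summand with $L^2(M)^{\otimes_B(n+1)}$. This gives (G4).

**Lemma 6.2.** *If $\mathcal G$ is rigid, then $c$ is a coboundary.*

**Proof.** Choose $s>0$ with $\|\theta_s(u)-u\|_2\le1/4$ for all $u\in\mathcal G$. Let $w\in L^\infty(\widetilde X)$ be the element of least $2$-norm in the closed convex hull of the functions $\theta_s(u)u^*=e^{ish_u}$. Then $\|w-1\|_2\le1/4$ and $\theta_s(u)wu^*=w$ for all $u\in\mathcal G$. Thus
$$w(x,\cdot)=e^{is\widehat{c(x,y)}}\,w(y,\cdot)\qquad((x,y)\in\mathcal R).$$
The set $Y=\{x:\|w(x,\cdot)-1\|_2\le1/2\}$ has positive measure. For equivalent points $x,y\in Y$,
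$$2-2e^{-s^2\|c(x,y)\|^2/2}=\big\|e^{is\widehat{c(x,y)}}-1\big\|_2^2\le1.$$
So $c$ is bounded on $\mathcal R|_Y$.

By ergodicity and the cocycle identity, for almost every $x$ the set $C_x=\{c(x,y):y\in Y\cap[x]\}$ is nonempty and bounded. Its circumcenter $\xi(x)$ depends measurably on $x$. Since $C_x=c(x,x')+C_{x'}$ for $x'\in[x]$, we obtain $c(x,x')=\xi(x)-\xi(x')$. ∎

**Proof of Theorem A.** Choose $c$ as in Lemma 6.1, and let $A\subset M=L_\nu(\mathcal R)$ be a Cartan subalgebra. Apply Theorem 2.2. Here $P=M$ is a factor.

In case (c) we have $p=1$, and Lemma 6.2 contradicts the choice of $c$.

In case (b), normalize the functional and restrict it to $L^\infty(\mathcal R)\subset\langle M,e_B\rangle$. This gives a state that is invariant under the full group and restricts to $\mu$ on $L^\infty(X)$. So $\mathcal R$ is amenable, and hence hyperfinite [CFW81]. Then $\beta_1^{(2)}(\mathcal R)=0$ by [Ga02], a contradiction.

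Hence $A\prec_ML^\infty(X)$, and $A$ is unitarily conjugate to $L^\infty(X)$. The assertion about groups follows because the orbit relation of a free pmp action of $\Gamma$ has the same $L^2$-Betti numbers as $\Gamma$ [Ga02]. ∎

**Proof of Corollary B.** Consider two Cartan subalgebras of $M$. If either associated relation has positive first $L^2$-Betti number, Theorem A shows that the two relations are isomorphic. Otherwise both numbers are zero. So the number depends only on $M$; denote it by $\beta_1(M)$.

By [Ga02], we have $\beta_1(M^t)=\beta_1(M)/t$ for $t>0$, and $\beta_1(L^\infty(X)\rtimes\Gamma)=\beta_1^{(2)}(\Gamma)$. The remaining assertions follow. ∎
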